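\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Bi-Lipschitz metrics with scalar curvature bounded below]{Regularity and Compactness of Bi-Lipschitz Metrics with Scalar Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this work, we show that a lower bound on scalar curvature forces regularity on metrics which are bi-Lipschitz to a fixed background, however large the bi-Lipschitz constant is. Functions with bounded Laplacian satisfy an a-priori $W^{2,\varepsilon}$ estimate. The exponent can be taken close to $2$ when the constant is close to $1$, and in dimensions at least four it must tend to $0$ as the constant grows. From this estimate we obtain a compactness theorem: every sequence of such metrics subconverges to an $L^\infty$ Riemannian metric, with convergence of the volume, the spectrum and all $p$-energies. As an application, we show that H\"older metrics with scalar curvature bounded below satisfy the Morrey-type condition of Lee--Liu after a change of coordinates.
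\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,h)$ be a closed connected Riemannian manifold with $n\geq3$. Given $\Lambda>1$ and $\kappa\in\R$, we consider the smooth metrics $g$ with
\begin{equation}\label{eq:class}
\Lambda^{-1}h\leq g\leq\Lambda h,\qquad R_g\geq\kappa,
\end{equation}
where $R_g$ is the scalar curvature. A measurable metric obeying the first condition is called $L^\infty$, bi-Lipschitz or uniformly Euclidean. If the Ricci curvature were bounded below, Bochner's formula
\[
\tfrac12\Delta|\nabla u|^2=|\nabla^2u|^2+\langle\nabla u,\nabla\Delta u\rangle+\Ric(\nabla u,\nabla u)
\]
would bound the Hessian of harmonic functions. That bound is the starting point of the Cheeger--Colding theory of limit spaces \cite{CC}. Scalar curvature does not control the last term, and we ask what regularity and compactness remain under \eqref{eq:class}.

When $\Lambda$ is close to $1$, much is known through the Ricci flow. Simon \cite{Si} smoothed such metrics for a uniform time by the Ricci-DeTurck flow. Bamler \cite{Ba} used the flow to reprove Gromov's theorem \cite{Gr} that scalar curvature lower bounds pass to $C^0$ limits, and Burkhardt-Guim \cite{BG} used it to define these bounds for continuous metrics. Jiang--Sheng--Zhang \cite{JSZ} showed that the flow preserves the distributional lower bounds of Lee--LeFloch \cite{LLF} for $W^{1,p}$ metrics with $p>n$; see \cite{LLS} for more recent work at critical regularity. Lee--Liu \cite{LL} constructed the flow for arbitrary $\Lambda$ under a Morrey-type condition, and proved the same preservation. With exponent two, their condition asks for $L,\delta>0$ such that
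\begin{equation}\label{eq:morrey}
\fint_{B_h(x,r)}|\nabla^hg|^2\,d\mu_h\leq Lr^{-2+\delta}
\end{equation}
on all small balls. This implies H\"older continuity, so the metric is again almost Euclidean at small scales. For general $L^\infty$ metrics, work has centred on Schoen's conjecture about removable singularities \cite{LM,CFZ,WWX}.

The compactness problem for scalar curvature was put forward by Gromov and Sormani, see \cite{So}. Versions of it have been proved for rotationally symmetric metrics \cite{PTW}, for warped products \cite{TW} and within a conformal class \cite{ATW}. Examples of Lee--Naber--Neumayer \cite{LNN}, Lee--Topping \cite{LT} and Kazaras--Xu \cite{KX} show that distance functions behave badly in the limit. For this reason Lee--Naber--Neumayer introduced, for $p>n$, the distances
\[
d_{p,g}(x,y)=\sup\Big\{w(x)-w(y):\int_M|dw|_g^p\,d\mu_g\leq1\Big\}.
\]
Using the Ricci flow, they proved $d_p$ compactness, with a rectifiable Riemannian limit, when Perelman's entropy is almost Euclidean. For large $\Lambda$ the class \eqref{eq:class} allows necks at arbitrarily small scales, so the entropy is not small and no uniform existence time for the flow can be expected.

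Our first theorem replaces Bochner's estimate. It assumes no smallness, continuity or symmetry. Here $B_r\subset\R^n$ is the Euclidean ball, $g_E$ is the Euclidean metric, and $\nabla$, $\Delta$ and pointwise norms are those of $g$.

\begin{theorem}\label{thm:hessian}
For $n\geq3$ and $\Lambda>1$ there are $\e\in(0,2)$ and $C>0$ with the following property. Suppose $g$ is a smooth metric on $B_2$ such that
\begin{enumerate}[(i)]
\item $\Lambda^{-1}g_E\leq g\leq\Lambda g_E$;
\item $R_g\geq-1$.
\end{enumerate}
Let $u$ be smooth and put $K=\|u\|_{L^2(B_2)}+\|\Delta u\|_{L^n(B_2)}$. Then
\begin{enumerate}[(a)]
\item $\|\nabla^2u\|_{L^\e(B_1)}\leq CK$;
\item $\big\||\nabla u|(\cdot+z)-|\nabla u|\big\|_{L^\e(B_1)}\leq CK|z|$ for all $z\in B_{1/2}$.
\end{enumerate}
Moreover, any given $\e<2$ is admissible if $\Lambda$ is close enough to $1$.
\end{theorem}

No exponent larger than $2$ is ever admissible, and for $n\geq4$ the exponent must tend to $0$ as $\Lambda\to\infty$; see Section~\ref{sec:sharp}. In form, (a) resembles Lin's estimate for equations in non-divergence form \cite{Lin}. The closest geometric result we know is Stern's inequality for harmonic maps from three-manifolds to the circle \cite{St}, which rests on the Gauss--Bonnet theorem for level sets.

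Part (b) says that $|\nabla u|$ cannot oscillate rapidly, although the coefficients of $g$ can. This leads to our main result.

\begin{theorem}\label{thm:compact}
Suppose $(M^n,h)$ is closed and connected, $n\geq3$, and $g_i$ are smooth metrics on $M$ such that
\begin{enumerate}[(i)]
\item $\Lambda^{-1}h\leq g_i\leq\Lambda h$ for some $\Lambda>1$;
\item $R_{g_i}\geq\kappa$ for some $\kappa\in\R$.
\end{enumerate}
Then there are a subsequence and a Borel Riemannian metric $g$ with $\Lambda^{-1}h\leq g\leq\Lambda h$ for which the following hold.
\begin{enumerate}[(a)]
\item There are uniformly Lipschitz maps $\Phi_i:M\to M$, converging uniformly to the identity, such that $\Phi_i^*g-g_i\to0$ in $L^p$ for all $p<\infty$.
\item $\mu_{g_i}\to\mu_g$ weakly, and for every $1<p<\infty$ the energies $\int|dw|^p_{g_i}d\mu_{g_i}$ $\Gamma$-converge in $L^p$ to $\int|dw|_g^pd\mu_g$. In particular the Laplace eigenvalues converge, and $d_{p,g_i}\to d_{p,g}$ uniformly for all $p>n$.
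\item If $u\in W^{1,2}(M)$ and $\Delta_gu\in L^\infty$, then $|du|_g$ is approximately differentiable almost everywhere.
\item $R_g\geq\kappa$ on every open set where $g$ is smooth.
\end{enumerate}
\end{theorem}

The manifold need not be spin. Statements like (d), in which a smooth limit is given in advance, go back to \cite{Gr}; Mazurowski--Yao \cite{MY} proved one for bi-Lipschitz convergence in measure in dimension three. The point of Theorem~\ref{thm:compact} is that a Riemannian limit exists at all. Without (ii), the limits of the volume and of the $p$-energies do not in general come from one metric (Remark~\ref{rem:laminate}). The convergence of volume may be compared with Colding's theorem \cite{Co}. Our hypotheses and topology differ from those of the intrinsic flat conjecture in \cite{So}, which we do not address.

Finally, we apply the same principle, that a scalar curvature lower bound gains a derivative in harmonic gauge, to the setting of \cite{LL}. It turns out that for H\"older metrics the condition \eqref{eq:morrey} is a consequence of the curvature bound.

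\begin{theorem}\label{thm:holder}
Let $g$ be a H\"older continuous metric on a closed connected manifold $M^n$ and let $\kappa\in\R$. The following are equivalent:
\begin{enumerate}[(i)]
\item $g$ is a uniform limit of smooth metrics with scalar curvature at least $\kappa$;
\item there is a $C^1$ diffeomorphism $\Phi$ of $M$ such that $\Phi_*g\in W^{1,2}$ satisfies \eqref{eq:morrey} and has distributional scalar curvature at least $\kappa$.
\end{enumerate}
\end{theorem}

The implication from (ii) to (i) is the theorem of Lee--Liu. We prove the converse.

The idea of Theorem~\ref{thm:hessian} is as follows. If $\psi$ is a spinor and $\phi$ is the Clifford product of $du$ with $\psi$, then $\nabla\phi$ contains the whole Hessian of $u$, while the Dirac operator applied to $\phi$ contains only $\Delta u$. The Lichnerowicz formula therefore controls the Hessian wherever a spinor of bounded energy is not small. Index theory provides such a spinor on a definite fraction of every cube, and a stopping time argument covers the rest.

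Section~\ref{sec:est} contains the proof of Theorem~\ref{thm:hessian}. Theorem~\ref{thm:compact} is proved in Section~\ref{sec:compact}, and Theorem~\ref{thm:holder}, by an independent argument, in Section~\ref{sec:app}. Section~\ref{sec:sharp} discusses the exponent.

\section{a-priori estimates}\label{sec:est}

We call a metric on an open subset of $\R^n$ \emph{$\Lambda$-Euclidean} if $\Lambda^{-1}g_E\leq g\leq\Lambda g_E$. We write $\partial$ for coordinate derivatives, $|E|$ for Lebesgue measure, $d\mu$ for the volume measure of $g$, and $\cM$ for the uncentred Hardy--Littlewood maximal operator. Unless stated otherwise, $C$ depends only on $n$ and $\Lambda$, and may vary from line to line. Dilating a ball of radius $r$ to unit size and multiplying the metric by $r^{-2}$ preserves $\Lambda$ and multiplies $R_g$ by $r^2$.

\subsection{Spinors of bounded energy}

Let $e_a=g^{-1/2}\partial_a$, a $g$-orthonormal frame. On the exterior algebra $\bigwedge^*\R^n$ let $c_a$ and $\hat c_a$ be the difference and the sum of exterior and interior multiplication by the $a$-th basis vector. The $c_a$ are skew, the $\hat c_a$ are symmetric, and
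\[
c_ac_b+c_bc_a=-2\delta_{ab},\quad \hat c_a\hat c_b+\hat c_b\hat c_a=2\delta_{ab},\quad c_a\hat c_b+\hat c_bc_a=0.
\]
By a \emph{spinor} we mean a function with values in this Clifford module. We put $c(\omega)=\sum\omega(e_a)c_a$ for a one-form $\omega$, so that $|c(\omega)\xi|=|\omega||\xi|$. The spin connection and Dirac operator are
\[
\nabla=d+\tfrac14\sum g(\nabla e_a,e_b)c_ac_b,\qquad D=\sum c_a\nabla_{e_a}.
\]
The $\hat c_a$ are parallel. We will use Kato's inequality $|d|\xi||\leq|\nabla\xi|$ and the Lichnerowicz formula \cite{LaM}
\begin{equation}\label{eq:lich}
D^2=\nabla^*\nabla+\tfrac14R_g.
\end{equation}

The next lemma uses Witten's deformation \cite{Wi}. Producing spinors of low energy from an index is an idea of Gromov--Lawson \cite{GL} and Vafa--Witten \cite{VW}.

\begin{lemma}\label{lem:osc}
Suppose $g$ is smooth and $\Lambda$-Euclidean near $\overline{B_r}$, and $X:\R^n\to\R^n$ is $L$-Lipschitz, such that
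\begin{enumerate}[(i)]
\item $R_g\geq\kappa$ on $B_r$;
\item $X(x)-x$ has compact support and $|X(x)-x|\leq r/4$.
\end{enumerate}
Then for every $\lambda>0$ there is a $W^{1,2}$ spinor $\xi$ with compact support in $B_r$, smooth if $X$ is smooth, such that $1-C\lambda^{-1}r^{-2}\leq\int|\xi|^2d\mu\leq1$ and
\begin{equation}\label{eq:osc}
\int|\nabla\xi|^2+\Big(\frac\kappa4+\lambda^2|X|^2-\lambda\sum_a|dX^a|\Big)|\xi|^2\,d\mu\leq\frac{C}{\lambda r^4}.
\end{equation}
Here $C=C(n,\Lambda,L)$.
\end{lemma}

\begin{proof}
Extend $g$ from $B_r$ to a smooth $\Lambda$-Euclidean metric on $\R^n$ which equals $g_E$ outside a compact set. Consider the odd operator $D_X=D+\lambda\sum X^a\hat c_a$ from $\mathcal H=\{\xi\in W^{1,2}:|x|\xi\in L^2\}$ to $L^2$. For $g=g_E$ and $X=x$ it is Witten's operator. Its square is a harmonic oscillator, and its kernel is spanned by the even spinor $e^{-\lambda|x|^2/2}$. So its restriction to even spinors has index one. Linear interpolation of $(g,X)$ with $(g_E,x)$ gives a norm continuous family of elliptic operators which agree outside a compact set. They are all Fredholm and have the same index. Hence there is $\psi\in\mathcal H$ with $D_X\psi=0$ and $\int|\psi|^2d\mu=1$.

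The anticommutator of $D$ and $\sum X^a\hat c_a$ is $\sum c(dX^a)\hat c_a$. Thus for all $\xi\in\mathcal H$,
\begin{equation}\label{eq:square}
\int|D_X\xi|^2d\mu\geq\int|D\xi|^2+\Big(\lambda^2|X|^2-\lambda\sum_a|dX^a|\Big)|\xi|^2\,d\mu.
\end{equation}
Taking $\xi=\psi$ gives $\int|X|^2|\psi|^2d\mu\leq C/\lambda$. No curvature bound on the extension is needed for this. Since $|X|\geq r/4$ outside $B_{r/2}$, the integral of $|\psi|^2$ over that region is at most $C\lambda^{-1}r^{-2}$. Now let $\xi=\chi\psi$, where $\chi\in C_c^\infty(B_r)$, $0\leq\chi\leq1$, $\chi=1$ on $B_{r/2}$ and $|d\chi|\leq C/r$. Then $D_X\xi=c(d\chi)\psi$, and \eqref{eq:osc} follows from \eqref{eq:square} and \eqref{eq:lich}.
\end{proof}

For a cube $Q$ of side $\ell(Q)$, let $Q^*$ be the concentric ball of radius $\sqrt n\,\ell(Q)$.

\begin{lemma}\label{lem:spinor}
Let $g$ be as in Theorem~\ref{thm:hessian}. There are $\ell_0,\theta\in(0,1)$ and $C_0>0$, depending only on $n,\Lambda$, such that every cube $Q\subset B_{5/4}$ with $\ell=\ell(Q)\leq\ell_0$ admits a Lipschitz spinor $\psi_Q$ with compact support in $Q^*$ and
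\begin{enumerate}[(a)]
\item $|\psi_Q|\leq1$ and $\int|\nabla\psi_Q|^2\leq C_0\ell^{n-2}$;
\item $|\{x\in Q:|\psi_Q|=1\}|\geq\theta|Q|$.
\end{enumerate}
Any given $\theta<1$ is admissible, with $C_0=C_0(n)$, if $\Lambda-1$ and $\ell_0$ are small in terms of $n$ and $\theta$.
\end{lemma}

\begin{proof}
Rescale so that $Q$ is the unit cube centred at the origin. Then $g$ is defined near $\overline{B_{1/(2\ell)}}$ and $R_g\geq-\ell^2$. It suffices to find a smooth spinor $\xi$ and a controlled constant $t>0$ with $\int|\nabla\xi|^2\leq C$ and $|\{|\xi|\geq t\}\cap Q|\geq\theta$. Indeed, we may then take $\psi_Q=\chi\xi/\max\{|\xi|,t\}$, where $\chi$ is a fixed cut-off function in $Q^*$ which equals one on $Q$.

Apply Lemma~\ref{lem:osc} with $X=x$, $r=1/2$ and $\lambda=\lambda(n,\Lambda)$ large. We get $\xi$ supported in $Q$ with $\int|\xi|^2d\mu\geq\frac12$ and $\int|\nabla\xi|^2\leq C$. The inequalities of Kato and Sobolev bound $\xi$ in $L^{2n/(n-2)}$. By H\"older's inequality,
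\[
\tfrac12\leq Ct^2+C|\{|\xi|\geq t\}|^{2/n}.
\]
A small $t$ gives the first assertion.

For the second, take $X=x$, $r=1/(2\ell)$ and $\lambda=1$. As $\Lambda\to1$ and $\ell\to0$ we have $\int|\nabla\xi|^2\leq C(n)$, and $v=|\xi|$ satisfies
\[
\int v^2dx=1+o(1),\qquad\int|\partial v|^2+|x|^2v^2\,dx\leq n+o(1).
\]
The lowest eigenvalue $n$ of the Euclidean harmonic oscillator is simple and isolated. Hence $v\to\pi^{-n/4}e^{-|x|^2/2}$ in $L^2$. If $t$ is half the infimum of this Gaussian on $Q$, then $|\{v<t\}\cap Q|\to0$.
\end{proof}

\subsection{Calder\'on--Zygmund estimate}

We need the estimate of $\nabla\phi$ by $D\phi$ below the exponent two. As in the work of Coulhon--Duong \cite{CD} and Sikora \cite{Sik} on Riesz transforms, the heat flow takes the place of averaging in the Calder\'on--Zygmund decomposition.

\begin{lemma}\label{lem:param}
Suppose $g$ is smooth and $\Lambda$-Euclidean on $B_2$ with $R_g\geq-1$. Let $B$ be a ball of radius $r$ with $5B\Subset B_2$, and let $b\in L^2$ be a spinor vanishing outside $B$. Then there is a smooth spinor $\beta$ supported in $4B$ with
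\[
\|D\beta-b\|_{L^2}\leq Cr^{-n/2}\|b\|_{L^1}.
\]
\end{lemma}

\begin{proof}
We may assume $b\neq0$ and, by approximation in $L^2$, that $b\in C_c^\infty(B)$. Solve $\partial_t\xi=-D^2\xi$ on $5B$ with $\xi(0)=b$ and zero boundary values. By \eqref{eq:lich} and Kato's inequality, $e^{-t/4}|\xi|$ is a subsolution of the scalar heat equation. The Gaussian upper bound for uniformly Euclidean metrics \cite{SC} gives, for $t\leq r^2$,
\[
|\xi(x,t)|\leq Ct^{-n/2}\int e^{-|x-y|^2/Ct}|b(y)|\,dy.
\]
Put $m=r^{-n}\|b\|_{L^1}$. Then $|\xi|\leq Cm$ at time $r^2$, and also on $5B\setminus2B$ for all $t\leq r^2$. The spinor $\zeta=\int_0^{r^2}\xi\,dt$ satisfies $D^2\zeta=b-\xi(r^2)$. On $5B\setminus2B$ we therefore have $|\zeta|\leq Cr^2m$ and $|D^2\zeta|\leq Cm$. For a cut-off function $\eta$ in this annulus, integration by parts gives
\[
\int\eta^2|D\zeta|^2d\mu\leq\int\eta^2|\zeta||D^2\zeta|+2\eta|d\eta||\zeta||D\zeta|\,d\mu.
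\]
Hence $\|D\zeta\|_{L^2(4B\setminus3B)}\leq Cr^{1+n/2}m$. Take $\chi\in C_c^\infty(4B)$ with $\chi=1$ on $3B$ and $|\chi|+r|d\chi|\leq C$, and let $\beta=\chi D\zeta$. Then
\[
D\beta-b=c(d\chi)D\zeta-\chi\xi(r^2),
\]
whose $L^2$ norm is at most $Cr^{n/2}m$.
\end{proof}

\begin{proposition}\label{prop:CZ}
There is $\kappa_0(n,\Lambda)\in(0,1]$ with the following property. Suppose $g$ is smooth and $\Lambda$-Euclidean on $B_2$ with $R_g\geq-\kappa_0$. Then for $1<s<2$ and every Lipschitz spinor $\phi$ supported in $B_1$,
\[
\|\nabla\phi\|_{L^s}\leq C(n,\Lambda,s)\|D\phi\|_{L^s}.
\]
\end{proposition}

\begin{proof}
If $\xi\in W^{1,2}$ has compact support in $B_2$, then $\|\xi\|_{L^2}\leq C\|\nabla\xi\|_{L^2}$ by the inequalities of Kato and Poincar\'e. For small $\kappa_0$, \eqref{eq:lich} therefore gives
\begin{equation}\label{eq:coercive}
\|\nabla\xi\|_{L^2}\leq C\|D\xi\|_{L^2}.
\end{equation}

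Put $F=D\phi$. For $\lambda\geq\lambda_0:=C(n)\|F\|_{L^1}$ the open set $\Omega=\{\cM|F|>\lambda\}$ lies in $B_{3/2}$. Take a Whitney cover of $\Omega$ by balls $B^j$: the balls $5B^j$ lie in $\Omega$ and have bounded overlap, and a fixed dilate of each $B^j$ meets the complement of $\Omega$. In particular $\int_{B^j}|F|\leq C\lambda|B^j|$. Partition $\Omega$ into measurable sets $E_j\subset B^j$ and put $b_j=F1_{E_j}$. Lemma~\ref{lem:param} gives $\beta_j$ supported in $4B^j$ with
\[
\|D\beta_j-b_j\|_{L^2}^2\leq C\lambda^2|B^j|.
\]
By bounded overlap $\sum D\beta_j$ converges in $L^2$, so $\sum\beta_j$ converges in $W^{1,2}$ by \eqref{eq:coercive}. The spinor $\tilde\phi=\phi-\sum\beta_j$ has $\nabla\tilde\phi=\nabla\phi$ almost everywhere outside $\Omega$, and
\[
\|D\tilde\phi\|_{L^2}^2\leq C\int_{\{|F|\leq\lambda\}}|F|^2+C\lambda^2|\Omega|.
\]
By \eqref{eq:coercive} and Chebyshev's inequality,
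\[
|\{|\nabla\phi|>\lambda\}|\leq C|\{\cM|F|>\lambda\}|+C\lambda^{-2}\int_{\{|F|\leq\lambda\}}|F|^2.
\]
Multiply by $\lambda^{s-1}$ and integrate over $\lambda\geq\lambda_0$. Since $1<s<2$, the maximal theorem bounds the result by $C\int|F|^s$. The range $\lambda<\lambda_0$ contributes at most $|B_1|\lambda_0^s\leq C\int|F|^s$.
\end{proof}

\subsection{Hessian estimate}

Let $g$ be as in Theorem~\ref{thm:hessian}, and put
\[
G_Q=\{x\in Q:|\psi_Q(x)|\geq\tfrac14\}.
\]
We show that a sparse family of these sets covers almost everything.

\begin{lemma}\label{lem:stop}
There is $\alpha(n,\Lambda)\in(0,2)$ such that every cube $Q_0\subset B_{5/4}$ with $\ell(Q_0)\leq\ell_0$ contains a countable family $\mathcal F$ of dyadic subcubes with
\begin{enumerate}[(a)]
\item $\sum_{Q\in\mathcal F}\ell(Q)^{n-\alpha}\leq C\ell(Q_0)^{n-\alpha}$;
\item $|Q_0\setminus\bigcup_{Q\in\mathcal F}G_Q|=0$.
\end{enumerate}
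Any given $\alpha<2$ is admissible if $\Lambda-1$ and $\ell_0$ are small enough; then $C$ depends also on $\alpha$.
\end{lemma}

\begin{proof}
We will find $\gamma<1$ such that, for every dyadic $Q\subset Q_0$, the set $Q\setminus G_Q$ is covered by dyadic subcubes $P$ with
\begin{equation}\label{eq:children}
\sum\ell(P)^{n-\alpha}\leq\gamma\,\ell(Q)^{n-\alpha}.
\end{equation}
Starting from $Q_0$ and iterating, we let $\mathcal F$ consist of all generations. Then (a) is a geometric series. A point in no $G_Q$ lies in a cube of every generation, which gives (b).

Rescale so that $\ell(Q)=1$. Let $v=|\psi_Q|$, so that $\int|\partial v|^2\leq C$, and write $v_P$ for its mean on $P$. Fix $\tau=2^{-k}<1$. We select two kinds of dyadic cubes.

The first kind are those of side $\tau$ with $v_P<\frac12$. By Poincar\'e's inequality, such a cube has $|P\cap\{v=1\}|\leq C\tau^2\int_P|\partial v|^2$. So their total volume is at most $1-\theta+C\tau^2$.

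The second kind are the maximal cubes among those with $\ell(P)\leq\tau$ and $\int_P|\partial v|^2>\ell(P)^{n-1-\alpha/2}$. They are disjoint, so for them $\sum\ell(P)^{n-\alpha}\leq C\tau^{1-\alpha/2}$. Summing over both kinds,
\begin{equation}\label{eq:sum}
\sum\ell(P)^{n-\alpha}\leq(1-\theta)\tau^{-\alpha}+C_1\tau^{1-\alpha/2}.
\end{equation}

Suppose $x\in Q$ lies in no selected cube. Let $P_j\ni x$ be the dyadic cube of side $2^{-j}\tau$. Then $v_{P_0}\geq\frac12$, and Poincar\'e's inequality gives $|v_{P_{j+1}}-v_{P_j}|\leq C(n)\ell(P_j)^{(2-\alpha)/4}$. Since $v$ is continuous, $v(x)\geq\frac14$ provided that
\begin{equation}\label{eq:tau}
C(n)\sum_{j\geq0}(2^{-j}\tau)^{(2-\alpha)/4}\leq\tfrac14.
\end{equation}

For general $\Lambda$, choose $\tau$ so that \eqref{eq:tau} holds and $C_1\tau^{1-\alpha/2}\leq\theta/4$ for all $\alpha\leq1$. Then choose $\alpha\in(0,1]$ with $(1-\theta)\tau^{-\alpha}\leq1-\theta/2$. By \eqref{eq:sum}, \eqref{eq:children} holds with $\gamma=1-\theta/4$.

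For the last assertion we use the second part of Lemma~\ref{lem:spinor}, so that $C_1=C_1(n)$. Given $\alpha<2$, choose $\tau$ with \eqref{eq:tau} and $C_1\tau^{1-\alpha/2}\leq\frac14$. Then choose $\theta$ with $(1-\theta)\tau^{-\alpha}\leq\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hessian}]
For later use we allow $u$ to take values in $\R^k$ with $k\leq n$, and we prove
\begin{equation}\label{eq:diff}
\|f(\cdot+z)-f\|_{L^\e(B_1)}\leq CK|z|
\end{equation}
for every locally Lipschitz function $f$ with $|f|\leq|\nabla u|$ and $|\nabla f|\leq|\nabla^2u|$. Part (b) is the case $f=|\nabla u|$.

By Meyers' theorem \cite{Me} there is $q(n,\Lambda)>2$ with
\begin{equation}\label{eq:meyers}
\|\nabla u\|_{L^q(B_{7/4})}\leq CK,
\end{equation}
and any given $q<\infty$ is admissible if $\Lambda$ is close to $1$. Define $s\in(1,2)$ by $\frac1s=\frac12+\frac1q$. Decrease $\ell_0$ so that $n\ell_0^2\leq\kappa_0$ and $\sqrt n\,\ell_0\leq\frac18$.

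Let $Q\subset B_{5/4}$ have side $\ell\leq\ell_0$, and write $\psi=\psi_Q$ and $v=|\psi|$. For each component of $u$, the spinor $\phi=c(du)\psi$ satisfies
\[
\nabla_a\phi=c(\nabla_adu)\psi+c(du)\nabla_a\psi,\qquad D\phi=-(\Delta u)\psi+\sum_ac_a\,c(du)\nabla_a\psi.
\]
Since $\sum_a|c(\nabla_adu)\psi|^2=v^2|\nabla^2u|^2$, it follows that
\[
v|\nabla^2u|\leq|\nabla\phi|+|\nabla u||\nabla\psi|,\qquad|D\phi|\leq v|\Delta u|+\sqrt n\,|\nabla u||\nabla\psi|.
\]
We apply Proposition~\ref{prop:CZ}, rescaled to $2Q^*$, and then H\"older's inequality:
\begin{equation}\label{eq:key}
\|v\nabla^2u\|_{L^s}\leq C\|\Delta u\|_{L^s(Q^*)}+C\|\nabla u\|_{L^q(Q^*)}\|\nabla\psi\|_{L^2}\leq CK\ell^{\frac n2-1}.
\end{equation}
Consequently
\begin{equation}\label{eq:product}
\|\partial(vf)\|_{L^s}\leq CK\ell^{\frac n2-1}.
\end{equation}
Writing $f_z=f(\cdot+z)$, we have $v(f_z-f)=\big((vf)_z-vf\big)-(v_z-v)f_z$. By \eqref{eq:product}, \eqref{eq:meyers} and $\|v_z-v\|_{L^2}\leq|z|\|\partial v\|_{L^2}$,
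\[
\|v(f_z-f)\|_{L^s(Q)}\leq CK|z|\ell^{\frac n2-1}.
\]
On $G_Q$ we have $v\geq\frac14$. So for $\e\leq s$ and $z\neq0$, H\"older's inequality gives
\[
\int_{G_Q}|\nabla^2u|^\e+\Big|\frac{f_z-f}{|z|}\Big|^\e\leq CK^\e\ell^{\,n(1-\frac\e s)+\e(\frac n2-1)}=CK^\e\ell^{\,n-\e(1+\frac nq)}.
\]
Take $\e=\min\{s,\alpha/(1+n/q)\}$. Cover $B_1$ by boundedly many cubes $Q_0\subset B_{5/4}$ of side $\ell_0$, and sum over the families of Lemma~\ref{lem:stop}. This proves (a) and \eqref{eq:diff}. Finally, $\e\to2$ as $\alpha\to2$ and $q\to\infty$.
\end{proof}

\begin{remark}\label{rem:precompact}
Interpolating \eqref{eq:diff} with \eqref{eq:meyers} gives $\|f_z-f\|_{L^2(B_1)}\leq CK|z|^\gamma$ for some $\gamma(n,\Lambda)>0$. By the Kolmogorov--Riesz theorem, the functions $f$ arising from all admissible $g$ and all $u$ with $K\leq1$ form a precompact subset of $L^2(B_1)$.
\end{remark}

\section{Compactness}\label{sec:compact}

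Let $g_i$ be as in Theorem~\ref{thm:compact}. After rescaling, the results of Section~\ref{sec:est} apply in small coordinate balls, uniformly in $i$. We will use two standard facts. First, minors of the derivative are weak-$*$ continuous along uniformly convergent, uniformly Lipschitz sequences. Second, a smooth function $u$ is $C\lambda$-Lipschitz on $\{\cM|du|\leq\lambda\}$, so its restriction to this set has a $C\lambda$-Lipschitz extension. This is the Lipschitz truncation of \cite{AF}.

Put $\rho_i=d\mu_{g_i}/d\mu_h$ and $A_i=\rho_ig_i^{-1}$, so that $\rho_i\Delta_{g_i}u=\dv_h(A_idu)$. After passing to a subsequence, $\rho_i\rightharpoonup\rho$ weak-$*$ in $L^\infty$. By the compactness theorem of Spagnolo and Murat--Tartar \cite{MT}, we may also assume that there is a symmetric, bounded and uniformly positive measurable tensor $A$ with the following property: if $u_i\rightharpoonup u$ in $W^{1,2}$ and $\dv_h(A_idu_i)$ converges in $W^{-1,2}$, then $A_idu_i\rightharpoonup A\,du$ in $L^2$. This property is local, so the theorem applies on $M$. We define the metric $g$ by
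\[
g^{-1}=\rho^{-1}A.
\]
The main task is to show that $\rho$ is the volume density of $g$.

Let $\cD=\{u\in W^{1,2}(M):\dv_h(A\,du)\in L^\infty\}$. It is dense in $W^{1,2}$, because $L^\infty$ is dense in $W^{-1,2}$. For $u\in\cD$ let $T_iu$ be the smooth function with the same $h$-mean as $u$ which solves
\[
\dv_h(A_i\,dT_iu)=e^{\Delta_h/i}\dv_h(A\,du).
\]
Then $T_i$ is linear, $\Delta_{g_i}T_iu$ is uniformly bounded, $T_iu\rightharpoonup u$ in $W^{1,2}$, and $A_idT_iu\rightharpoonup A\,du$.

\begin{lemma}\label{lem:gram}
For $u,u'\in\cD$ we have $\langle dT_iu,dT_iu'\rangle_{g_i}\to\langle du,du'\rangle_g$ in $L^1(M)$.
\end{lemma}

\begin{proof}
By polarization we may take $u'=u$. Let $u_i=T_iu$. For smooth $\varphi$,
\[
\int\varphi\rho_i|du_i|_{g_i}^2d\mu_h=-\int u_iA_i(du_i,d\varphi)+\varphi u_i\dv_h(A_idu_i)\,d\mu_h,
\]
which converges to $\int\varphi\rho|du|_g^2d\mu_h$. By Remark~\ref{rem:precompact}, the functions $|du_i|_{g_i}$ are precompact in $L^2$. Any subsequential limit $f\geq0$ satisfies $\rho f^2=\rho|du|_g^2$, so $f=|du|_g$.
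\end{proof}

\begin{proposition}\label{prop:volume}
We have $\rho\,d\mu_h=d\mu_g$.
\end{proposition}

\begin{proof}
Work in a coordinate ball $B$, and now let $\rho_i$ and $\rho$ denote densities with respect to $dx$. Let $u\in\cD^n$, $u_i=T_iu$ and $J_i=\det(\partial u_i)/\rho_i$. Thus $J_i$ is the determinant of $du_i$ in an oriented $g_i$-orthonormal frame. The function $P\mapsto\det P/|P|^{n-1}$, extended by zero at $P=0$, is Lipschitz and $SO(n)$-invariant. So a dimensional multiple of $J_i/|du_i|_{g_i}^{n-1}$ is an admissible $f$ in \eqref{eq:diff}. By Remark~\ref{rem:precompact} and Lemma~\ref{lem:gram}, along a subsequence $J_i$ converges almost everywhere to a function $J$ with
\begin{equation}\label{eq:J}
J^2=\det\big(\langle du^a,du^b\rangle_g\big)=\frac{(\det\partial u)^2}{\det g}.
\end{equation}

Since $|du_i|_{g_i}$ converges in $L^2$, we may also assume that $|\partial u_i|\leq G$ on $B$ for a single $G\in L^2$, and that $u_i\to u$ almost everywhere. Let $E=B\cap\{\cM G\leq\lambda\}$ with $\lambda$ large. The maps $u_i|_E$ have $C\lambda$-Lipschitz extensions. These subconverge uniformly to a Lipschitz map which agrees with $u$ almost everywhere on $E$. Two Sobolev maps have the same derivative almost everywhere on the set where they agree. Hence the weak continuity of determinants gives $\rho_iJ_i\rightharpoonup\det\partial u$ on $E$. On the other hand $J_i\to J$ boundedly on $E$, so $\rho_iJ_i\rightharpoonup\rho J$ there. Letting $\lambda\to\infty$, we get $\rho J=\det\partial u$ almost everywhere in $B$.

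By \eqref{eq:J}, $\rho=\sqrt{\det g}$ almost everywhere on $\{\det\partial u\neq0\}$. We can choose $u$ arbitrarily close in $W^{1,2}(B)$ to the coordinate map. The complement of this set then has arbitrarily small measure.
\end{proof}

\begin{lemma}\label{lem:maps}
There are uniformly Lipschitz maps $\Phi_i:M\to M$, converging uniformly to the identity, such that for all smooth $w,w'$,
\[
\langle d(w\circ\Phi_i),d(w'\circ\Phi_i)\rangle_{g_i}\to\langle dw,dw'\rangle_g\quad\text{in measure.}
\]
\end{lemma}

\begin{proof}
Let $\iota:M\to\R^m$ be a smooth embedding, with nearest point projection $\pi$. Choose $u^{(k)}\in\cD^m$ converging to $\iota$ in $W^{1,2}$. If $k(i)\to\infty$ slowly enough, then by Lemma~\ref{lem:gram} the maps $U_i=T_iu^{(k(i))}$ converge to $\iota$ in $L^2$, and
\begin{equation}\label{eq:U}
\langle dU_i^a,dU_i^b\rangle_{g_i}\to\langle d\iota^a,d\iota^b\rangle_g
\end{equation}
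in $L^1$. The limit is bounded, so $|dU_i|_h\leq L+\eta_i$ with $L$ constant, $\eta_i\geq0$ and $\eta_i\to0$ in $L^2$. The maps $U_i$ are uniformly Lipschitz on $\{\cM\eta_i\leq1\}$, and the measure of the complement tends to zero. Replace $U_i$ by a uniformly Lipschitz extension from this set. Then $U_i\to\iota$ uniformly, and \eqref{eq:U} holds in measure. For large $i$ put $\Phi_i=\pi\circ U_i$. The assertion follows from the chain rule applied to $w\circ\pi$ and $w'\circ\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
In a coordinate ball $B$ we write $\rho_i=\sqrt{\det g_i}$, $\rho=\sqrt{\det g}$, $X_i=x\circ\Phi_i$ and $P_i=\partial X_i$. By Proposition~\ref{prop:volume} and Lemma~\ref{lem:maps},
\begin{equation}\label{eq:G}
\rho_i\rightharpoonup\rho,\qquad H_i:=P_ig_i^{-1}P_i^T\to g^{-1}\quad\text{boundedly in measure.}
\end{equation}

\emph{Proof of (b).} The convergence of volume is Proposition~\ref{prop:volume}. For smooth $w$, Lemma~\ref{lem:maps} gives
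\[
\int|d(w\circ\Phi_i)|_{g_i}^pd\mu_{g_i}\to\int|dw|_g^pd\mu_g.
\]
By density, every $w\in W^{1,p}$ has a recovery sequence.

For the lower bound, let $w_i\rightharpoonup w$ in $W^{1,p}$. The columns $Y_{i,a}$ of the adjugate of $P_i$ are bounded, divergence free vector fields, and they converge weak-$*$ to $\partial_a$. Hence $Y_{i,a}(w_i)=\dv(w_iY_{i,a})\rightharpoonup\partial_aw$ in $L^p(B)$. The matrix $g_i(Y_{i,a},Y_{i,b})$ equals $\rho_i^2\operatorname{adj}H_i$, and $\operatorname{adj}H_i\to\rho^{-2}g$. So if $W$ is a bounded measurable vector field on $B$, the fields $W_i=\rho\rho_i^{-1}W^aY_{i,a}$ satisfy $|W_i|_{g_i}\to|W|_g$ boundedly in measure. With $p'=p/(p-1)$,
\begin{align*}
\int_BW(w)\,d\mu_g&=\lim\int_BW_i(w_i)\,d\mu_{g_i}\\
&\leq\Big(\int_B|W|_g^{p'}d\mu_g\Big)^{1/p'}\liminf\Big(\int_B|dw_i|_{g_i}^pd\mu_{g_i}\Big)^{1/p}.
\end{align*}
By duality,
\begin{equation}\label{eq:liminf}
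\int_B|dw|_g^p\,d\mu_g\leq\liminf\int_B|dw_i|_{g_i}^p\,d\mu_{g_i}.
\end{equation}
Summing over disjoint balls which cover almost all of $M$ completes the proof of $\Gamma$-convergence. The eigenvalues converge by the min-max principle and the compactness of $W^{1,2}\subset L^2$. The distances $d_p$ converge uniformly by the compactness of $W^{1,p}\subset C^0$ for $p>n$.

We can now check the bounds on $g$. Let $w$ be smooth. Taking $w_i=w$ in \eqref{eq:liminf} on all balls gives $|dw|_g\leq\sqrt\Lambda|dw|_h$. Also $d(w\circ\Phi_i)\rightharpoonup dw$ and $|d(w\circ\Phi_i)|_h\leq\sqrt\Lambda|d(w\circ\Phi_i)|_{g_i}$, which gives $|dw|_h\leq\sqrt\Lambda|dw|_g$. So $g$ has a Borel representative with $\Lambda^{-1}h\leq g\leq\Lambda h$ everywhere.

\emph{Proof of (a).} By \eqref{eq:G}, $|\det P_i|=\rho_i\sqrt{\det H_i}\rightharpoonup1$. Thus the integral over $M$ of the absolute $h$-Jacobian of $\Phi_i$ tends to $\mu_h(M)$. For large $i$ the map $\Phi_i$ is homotopic to the identity, hence surjective. By the area formula, its multiplicity function tends to $1$ in $L^1$. Moreover, the absolute Jacobian has a uniform positive lower bound outside a set of measure $o(1)$. The area formula now gives
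\[
\mu_h(\Phi_i^{-1}(E))\leq C\mu_h(E)+o(1)
\]
for every Borel set $E$. Together with Lusin's theorem, this shows that $g_{ab}\circ\Phi_i\to g_{ab}$ in measure. So $P_ig_i^{-1}P_i^T-(g\circ\Phi_i)^{-1}\to0$ in measure. Inverting, we find that $P_i^T(g\circ\Phi_i)P_i-g_i\to0$ in measure. These tensors are uniformly bounded, and (a) follows.

\emph{Proof of (c).} Here $u\in\cD$. For each small dyadic cube $Q$ in a chart, let $v_i=|\psi_Q|$ be given by Lemma~\ref{lem:spinor} for $g_i$. Along a subsequence, $v_i$ converges in $L^2$ to some $v^Q\in W^{1,2}$ with $0\leq v^Q\leq1$ and $\int_Qv^Q\geq\theta|Q|$. By \eqref{eq:product} and Lemma~\ref{lem:gram}, $v^Q|du|_g\in W^{1,s}$. Sobolev functions are approximately differentiable almost everywhere, so the same is true of $|du|_g$ on $\{v^Q>0\}$. The union of these sets fills at least the fraction $\theta$ of every small dyadic cube. By Lebesgue's density theorem it has full measure.

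\emph{Proof of (d).} Let $x$ be $g$-normal coordinates on $B_{3r}$, centred at a point $x_0$ near which $g$ is smooth. Constants may now depend on this chart, but not on $i$ or $\lambda$. Using a cut-off function, extend $X_i$ from $B_r$ to $\R^n$ so that $X_i=x$ outside $B_{2r}$. For $\lambda\geq1$ and large $i$, Lemma~\ref{lem:osc} applies to $(g_i,X_i)$. The resulting functions $|\xi_i|$ are bounded in $W_0^{1,2}(B_r)$. By \eqref{eq:G} and \eqref{eq:liminf}, a weak limit $v$ satisfies $\int v^2d\mu_g=1+O(\lambda^{-1})$ and
\[
\int|dv|_g^2+\Big(\frac\kappa4+\lambda^2|x|^2-\lambda\sum_a|dx^a|_g\Big)v^2\,d\mu_g\leq\frac C\lambda.
\]
In particular $\lambda\int|x|^2v^2\leq C$. Let $\varrho=|x|^2/2$. In normal coordinates $|d\varrho|_g=|x|$, and
\begin{align*}
\Delta_g\varrho&=n-\tfrac13\Ric_{x_0}(x,x)+O(|x|^3),\\
\sum_a|dx^a|_g&=n+\tfrac16\Ric_{x_0}(x,x)+O(|x|^3).
\end{align*}
Completing the square and integrating by parts, we obtain
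\begin{equation}\label{eq:expand}
\int|dv+\lambda v\,d\varrho|_g^2+\Big(\frac\kappa4-\frac\lambda2\Ric_{x_0}(x,x)-C\lambda|x|^3\Big)v^2\,d\mu_g\leq\frac C\lambda.
\end{equation}
The first term is therefore bounded. So $\tilde v(y)=\lambda^{-n/4}v(y/\sqrt\lambda)$ satisfies
\[
\int|\partial\tilde v|^2+(|y|^2-n)\tilde v^2\,dy=\int|\partial\tilde v+y\tilde v|^2dy\leq\frac C\lambda,
\]
and $\int\tilde v^2dy\to1$ as $\lambda\to\infty$. By the spectral gap, $\tilde v$ tends to $\pi^{-n/4}e^{-|y|^2/2}$ in the form norm of the oscillator. In particular $|y|\tilde v$ converges in $L^2$. Hence $\lambda\int\Ric_{x_0}(x,x)v^2d\mu_g\to\frac12R_g(x_0)$ and $\lambda\int|x|^3v^2\to0$. Dropping the first term of \eqref{eq:expand} gives $\kappa\leq R_g(x_0)$.
\end{proof}

\begin{remark}\label{rem:laminate}
The curvature hypothesis cannot be dropped. On the flat torus let $g_i=a(ix^1)^2g_E$, where $a>0$ is periodic and non-constant, and write $\langle\cdot\rangle$ for the mean. The volume densities converge to $\langle a^n\rangle$. For functions of $x^2$ alone, the limiting $p$-energy density is $\langle a^{n-p}\rangle|\partial_2w|^p$. A limit as in (b) would satisfy $|dx^2|_g^p=\langle a^{n-p}\rangle/\langle a^n\rangle$ for all $p$, which contradicts the strict H\"older inequality.
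\end{remark}

\section{Applications: the Morrey-type condition for H\"older metrics}\label{sec:app}

In coordinates, the distributional scalar curvature \cite{LLF} of a metric $g\in C^0\cap W^{1,2}$ is
\[
\langle R_g,u\rangle=\int-V^k\partial_k\big(u\sqrt{\det g}\big)+Fu\sqrt{\det g}\;dx,
\]
where
\begin{align*}
V^k&=g^{ij}\Gamma_{ij}^k-g^{ik}\Gamma_{ji}^j,\\
F&=-\partial_kg^{ij}\Gamma_{ij}^k+\partial_kg^{ik}\Gamma_{ji}^j+g^{ij}\big(\Gamma_{kl}^k\Gamma_{ij}^l-\Gamma_{jl}^k\Gamma_{ik}^l\big).
\end{align*}
One says that $R_g\geq\kappa$ if $\langle R_g,u\rangle\geq\kappa\int u\,d\mu_g$ for all test functions $u\geq0$. For smooth $g$ the pairing equals $\int R_gu\,d\mu_g$. It is continuous in $g$ and $u$ for the $C^0\cap W^{1,2}$ topology. By approximation, we may use compactly supported test functions in $C^0\cap W^{1,2}$, and the pairing is invariant under $C^2$ changes of coordinates.

Suppose that the coordinates are harmonic. With $\sigma=\log\sqrt{\det g}$, this means that $g^{ij}\partial_ig_{jk}=\partial_k\sigma$. Put $T=g^{ia}g^{jb}g^{kc}\partial_ig_{jk}\partial_bg_{ac}$. Substituting the Christoffel symbols gives the pointwise identities
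\[
V^k=-g^{ik}\partial_i\sigma,\qquad F+|d\sigma|^2=\tfrac12T-\tfrac14|\partial g|^2,
\]
where norms are taken with $g$. Moreover
\[
N:=T-|d\sigma|^2=g^{ia}g^{jb}g^{kc}\big(\partial_ig_{jk}\partial_bg_{ac}-\partial_bg_{jk}\partial_ig_{ac}\big)
\]
is a combination of $2\times2$ minors of $\partial g$. With $w=e^{-\sigma/2}$ we arrive at
\begin{equation}\label{eq:harm}
\langle R_g,\varphi w\rangle=\int-2\langle dw,d\varphi\rangle+\varphi w\Big(\frac12N-\frac14|\partial g|^2\Big)\,d\mu_g.
\end{equation}

\begin{lemma}\label{lem:cacc}
Consider smooth $\Lambda$-Euclidean metrics on $B_{2r}$ with $R_g\geq\kappa$, for which the coordinates are harmonic.
\begin{enumerate}[(a)]
\item If the oscillation $\omega$ of the coefficients of $g$ is at most $\omega_0(n,\Lambda)$, then
\[
\int_{B_r}|\partial g|^2\leq C\big(\omega r^{n-2}+|\kappa|r^n\big).
\]
\item If such metrics $g_i$ converge to $g$ uniformly and weakly in $W^{1,2}$, then $R_g\geq\kappa$ in the distributional sense.
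\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\varphi=\eta^2$ in \eqref{eq:harm}, where $\eta$ is a standard cut-off function in $B_{2r}$ which equals one on $B_r$. Since $\Delta=g^{ij}\partial_i\partial_j$, the first term equals $2\int(w-w(0))\Delta\varphi\,d\mu_g\leq C\omega r^{n-2}$. The term with $N$ is a sum of integrals
\[
\int\zeta\,(\partial_if\,\partial_bk-\partial_bf\,\partial_ik)\,dx=-\int(f-f(0))(\partial_i\zeta\,\partial_bk-\partial_b\zeta\,\partial_ik)\,dx.
\]
Here $f$ and $k$ are coefficients of $g$, and $\zeta$ is $\eta^2$ times a smooth function of $g$. So this term is at most $C\omega\int(\eta^2|\partial g|^2+|\partial\eta|^2)$. For small $\omega$, its first part is absorbed by the last term of \eqref{eq:harm}. The left side of \eqref{eq:harm} is at least $-C|\kappa|r^n$, and (a) follows.

For (b), note that the coordinates are harmonic for $g$, so \eqref{eq:harm} holds for $g$. Fix a smooth test function $\varphi\geq0$. The first term on the right converges. The minors of $\partial g_i$ are bounded in $L^1$ and converge as distributions, hence weakly as measures. Their coefficients converge uniformly, so the term with $N$ converges. The last term is weakly upper semicontinuous. Therefore
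\[
\langle R_g,\varphi w\rangle\geq\limsup\,\langle R_{g_i},\varphi w_i\rangle\geq\kappa\int\varphi w\,d\mu_g.
\]
By approximation we may take $\varphi=u/w$ for any test function $u\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Assume (ii). Lee--Liu \cite[Theorem 1.1 and Section 4]{LL} show that a metric with \eqref{eq:morrey} and distributional scalar curvature at least $\kappa$ is the uniform limit, as $t\to0$, of a smooth Ricci-DeTurck flow with $R\geq\kappa$. Pull this flow back by smooth diffeomorphisms which converge to $\Phi$ in $C^1$. This gives (i).

Assume (i), with $g\in C^\alpha$ and $0<\alpha<1$. We first make the approximating metrics uniformly H\"older. By \cite{Si}, their Ricci-DeTurck flows, with a fixed smooth background close to $g$, subconverge to a smooth flow $g(t)$ on a time interval $(0,t_0]$. It satisfies $|\partial g(t)|\leq Ct^{-1/2}$, and $g(t)\to g$ uniformly as $t\to0$. By the maximum principle for the approximating flows, $R_{g(t)}\geq\kappa$. In coordinates,
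\[
\big|(\partial_t-g^{ab}\partial_a\partial_b)g\big|\leq C(|\partial g|^2+1).
\]
Hence $f=|g(x,t)-g(x_0,0)|^2$ satisfies $(\partial_t-g^{ab}\partial_a\partial_b)f\leq C$ wherever $f$ is small. This is the case on a parabolic neighbourhood of $(x_0,0)$ of uniform size. For large $C_1$ and then large $C_2$, the function $C_2(|x-x_0|^2+C_1t)^\alpha$ is an upper barrier for $f$ there. It follows that
\[
|g(x,t)-g(y,t)|\leq C\min\Big\{(|x-y|+\sqrt t)^\alpha,\frac{|x-y|}{\sqrt t}\Big\}\leq C|x-y|^\beta,
\]
where $\beta=\alpha/(1+\alpha)$. So the metrics $g_i=g(1/i)$ are bounded in $C^\beta$.

By the Schauder estimates in divergence form \cite[Chapter 8]{GT}, each point has a neighbourhood with $g_i$-harmonic coordinates which are bounded in $C^{1,\beta}$ together with their inverses. They subconverge in $C^1$ to $g$-harmonic coordinates. The coefficients of $g_i$ in these coordinates are bounded in $C^\beta$ and converge uniformly to those of $g$. By Lemma~\ref{lem:cacc}, in its harmonic coordinates $g$ is in $W^{1,2}$, has $R_g\geq\kappa$ in the distributional sense, and satisfies $\fint_{B_r(x)}|\partial g|^2\leq Cr^{-2+\beta}$ on all small balls.

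It remains to find a $C^1$ diffeomorphism $\Phi$ of $M$ which is $C^2$ when the domain is given these harmonic charts. Let $\iota$ and $\pi$ be as in Lemma~\ref{lem:maps}, and let $A=(d\mu_g/d\mu_h)g^{-1}$. Approximate $A\,d\iota\in C^\alpha$ in $C^\beta$ by smooth vector fields $Z$. Solve $\dv_h(A\,dU)=\dv_hZ$, with $U$ having the same mean as $\iota$. By the Schauder estimates $U$ is $C^1$ close to $\iota$, so $\Phi=\pi\circ U$ is a $C^1$ diffeomorphism. The function $\Delta_gU$ is H\"older continuous. On a ball in a harmonic chart, solve $g^{ab}\partial_a\partial_bU'=\Delta_gU$ with $U'=U$ on the boundary. Then $U'$ is $C^2$ in the interior \cite[Chapter 6]{GT}. Since the coordinates are harmonic, $U'-U$ is weakly $g$-harmonic, and so it vanishes by the maximum principle. Thus $\Phi$ is $C^2$ in the harmonic charts, and both properties pass to $\Phi_*g$.
\end{proof}

\section{Sharpness of the exponent}\label{sec:sharp}

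\begin{proposition}\label{prop:example}
Let $n\geq4$ and $\e>0$. There are $\Lambda>1$ and smooth $\Lambda$-Euclidean metrics $g_k$ on $B_2$ with $R_{g_k}>0$ such that $u=x^4$ is $g_k$-harmonic and $\|\nabla^2u\|_{L^\e(B_1)}\to\infty$.
\end{proposition}

\begin{proof}
We build a self-similar tree of connected sums in $\R^3$. For small $\lambda$ there are disjoint closed balls $\overline{B_\lambda(x_j)}\subset B_{1/2}\subset\R^3$, $1\leq j\leq m$, with $m\lambda^{3-\e}>1$. Let $P=\overline{B_1}\setminus\bigcup B_\lambda(x_j)$.

The function $w=\sum|x-x_j|^{-1/2}$ is strictly superharmonic. So $w^4g_E$ has positive scalar curvature on $\R^3\setminus\{x_1,\dots,x_m\}$. Each of its $m+1$ ends is smoothly asymptotic to a round cylinder. Far out on each end we make the metric exactly cylindrical and then change the radius slowly, which keeps the scalar curvature positive. Truncate the ends and reparametrize them radially. We obtain a metric $\gamma$ on $P$ with $R_\gamma>0$, equal to $|x|^{-2}g_E$ near $\partial B_1$ and to $\lambda^2|x-x_j|^{-2}g_E$ near $\partial B_\lambda(x_j)$. Choose a non-constant function $f>0$ on $P$, equal to one near $\partial P$, so close to one in $C^2$ that $R_\gamma-2f^{-1}\Delta_\gamma f>0$.

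Extend the coefficient matrix of $\gamma$ and the function $f$ into each hole by composing with $x\mapsto(x-x_j)/\lambda$. Repeat this for $k$ generations. Fill the remaining holes in the same way with a fixed metric of positive scalar curvature on $\overline{B_1}$ which equals $|x|^{-2}g_E$ near the boundary, and use $|x|^{-2}g_E$ outside $B_1$. Put $f=1$ on these pieces. We get smooth $\gamma_k$ and $f_k$, whose coefficients have bounds and ellipticity independent of $k$. The metrics
\[
g_k=\gamma_k+f_k^2(dx^4)^2+(dx^5)^2+\dots+(dx^n)^2
\]
are $\Lambda$-Euclidean on $B_2\subset\R^n$ for a fixed $\Lambda$, and $R_{g_k}=R_{\gamma_k}-2f_k^{-1}\Delta_{\gamma_k}f_k>0$. The function $u=x^4$ is harmonic with $|\nabla u|=1/f_k$, so $|\nabla^2u|\geq|d(1/f_k)|$. The $m^k$ cells of generation $k$ contribute at least $c(m\lambda^{3-\e})^k$ to $\int_{B_1}|\nabla^2u|^\e$.
\end{proof}

\begin{remark}
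No $\e>2$ is admissible in Theorem~\ref{thm:hessian} for any $\Lambda>1$. For $b<1$, consider the product of $\R^{n-2}$ with the cone $dr^2+b^2r^2d\vartheta^2$. The Hessian of the harmonic function $r^{1/b}\cos\vartheta$ has size $r^{1/b-2}$. If $b$ is close to $1$, this is not in $L^\e$, and the cone is a limit of smooth $\Lambda$-Euclidean metrics of non-negative curvature. The harmonic functions with the same boundary values converge smoothly away from the axis, so by Fatou's lemma their Hessians are unbounded in $L^\e$.
\end{remark}

\end{document}
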